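\documentclass{amsart}
\usepackage{amssymb,amsfonts,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sj}{\mathsf{j}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Self-shrinkers asymptotic to singular cones]{Uniqueness of self-shrinkers asymptotic to singular cones: the sharp angle}
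\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cC$ be an $m$-dimensional cone in $\R^{n+m}$ with arbitrary singularities. We show that a self-shrinker is determined by $C^1$ convergence to $\cC$ over one smooth piece of the link, provided that this piece contains a compact geodesic ball of radius greater than $\pi/4$. Nothing is assumed over the rest of the link. The result fails for the open ball of radius $\pi/4$, in every dimension $m\ge2$ and every codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An immersion $F:M^m\to\R^{n+m}$ is a self-shrinker if its mean curvature vector satisfies
\[ H=-\frac{F^\perp}{2}. \]
Equivalently, the family $\sqrt{-t}\,F$, $t<0$, moves by mean curvature. Throughout, $m\ge2$ and $n\ge1$.

Let $\Gamma^{m-1}$ be a connected manifold without boundary, and let $\gamma:\Gamma\to S^{n+m-1}$ be a smooth immersion. We give $\Gamma$ the induced metric, and we do not assume that it is compact or complete. The cone over $\gamma$ is
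\[ \cC:\R\times\Gamma\to\R^{n+m},\qquad \cC(s,\theta)=e^s\gamma(\theta). \]
The \emph{depth} of a point $p\in\Gamma$ is
\[ \delta(p)=\sup\{d>0:\ \text{the closed metric ball }\bar B_d(p)\text{ is compact}\}\in(0,\infty]. \]
The typical example is a component $\Gamma$ of the regular part of the link of a closed singular cone. There $\delta(p)$ is at least the angle between the ray through $p$ and the singular set.

A \emph{sheet} over $\Gamma$ is a self-shrinking normal graph over $\cC$ whose blow-downs converge to $\cC$ in $C^1$ on compact sets. A shrinker is \emph{asymptotic to $\cC$ over $\Gamma$} if it contains a sheet (Definition \ref{sheet}). We prove the following theorem.

\begin{thm}\label{main}
Suppose that $\delta(p)>\pi/4$ for some $p\in\Gamma$. Then any two sheets over $\Gamma$ coincide near infinity over every compact subset of $\Gamma$.

Consequently, let $O\subset\R^{n+m}$ be open, and let $F_i:M_i\to O$, $i=1,2$, be proper self-shrinking immersions of connected manifolds without boundary. If both are asymptotic to $\cC$ over $\Gamma$, then $F_1(M_1)=F_2(M_2)$.
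\end{thm}

Away from $\Gamma$, the two shrinkers need not converge smoothly, and their limit cones are not assumed to be regular or equal. The constant $\pi/4$ is optimal, and so is the strict inequality.

\begin{thm}\label{sharp}
Let $\Gamma=\{\theta\in S^{m-1}:\theta_1>|\theta_2|\}\subset S^{n+m-1}$, so that $\cC$ is a flat wedge with a right angle and $\max_\Gamma\delta=\pi/4$. Besides $\cC$ itself, there is a sheet over $\Gamma$ which converges smoothly to $\cC$ and contains no open piece of $\cC$.
\end{thm}

Uniqueness for embedded hypersurfaces asymptotic to a regular cone is due to Lu Wang \cite{Wang}, and Bernstein \cite{Ber} found an elliptic proof. Khan \cite{Khan} extended it to immersions of any codimension that converge smoothly with multiplicity. In these theorems the link is closed, so $\delta\equiv\infty$. The closest result for singular cones is that of Liu \cite{Liu}, who treats embedded ends asymptotic to $\cC_0\times\R^k$ with $\cC_0$ regular. Such a link has points of depth $\pi/2$. Liu's Carleman weight uses the product structure, and is posed on a sector of angular radius $\arccos\frac14\approx75.5^\circ$. Theorem \ref{main} needs no structure on the cone and only a radius above $45^\circ$.

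The arguments of Wang and Liu adapt the backward uniqueness method of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}. For the heat equation with bounded lower order terms in a flat cone, backward uniqueness was proved for opening angles above about $109.5^\circ$ by Li and \v{S}ver\'ak \cite{LS}, above $99^\circ$ by Wu and Wang \cite{WW}, and above $95^\circ$ in the plane by R\"uland \cite{Ru}. An example of Escauriaza shows that it fails below $90^\circ$, and $90^\circ$ is conjectured in \cite{LS} to be the threshold. That paper also reports an announcement of this threshold for the unperturbed heat equation. Our theorems establish the opening angle $90^\circ$ for the self-shrinker system, with the link allowed to be curved. They do not settle the conjecture of \cite{LS}, because we use self-similarity and analyticity.

Our proof of uniqueness uses no Carleman estimate. We let the radius $e^s$ become complex. In the variable $\alpha=\im s$, the shrinker equation is a perturbed wave equation on $\Gamma$, and for $0\le\alpha\le\pi/2$ its large drift term acts as \emph{damping}. By finite speed of propagation, a sheet extends boundedly up to the angle $\alpha=\min\{\delta(p),\pi/2\}$ (Section \ref{complex}). Two sheets differ by $O(\exp(-ce^{2s}))$ for real $s$, and this is incompatible with boundedness beyond the angle $\pi/4$ unless they agree (Section \ref{unique}). The idea of viewing an elliptic equation as hyperbolic in imaginary directions goes back to H.~Lewy; see \cite{Gar}. The final step is Watson's uniqueness theorem for asymptotic series \cite{Wat}. Theorem \ref{sharp}, proved in Section \ref{example}, is a nonlinear, endpoint counterpart of Escauriaza's example.

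We record three consequences. The first deals with multiplicity.

\begin{cor}\label{mult}
Suppose that $\delta(p)>\pi/4$ for some $p$, and let $\Gamma'\to\Gamma$ be a connected finite covering. Then every sheet over $\Gamma'$ is, near infinity, the pullback of a sheet over $\Gamma$.
\end{cor}

An end that converges with multiplicity in the sense of \cite{Khan} is a sheet over such a covering. Hence Theorem \ref{main} and Corollary \ref{mult}, with $O$ the complement of a closed ball, contain the uniqueness theorems for shrinkers in \cite{Wang,Khan,Liu}. They also give the immersed version of Liu's theorem, which is anticipated but not proved in \cite{Liu}.

\begin{cor}\label{symm}
Let $F$ be a connected self-shrinker asymptotic to $\cC$ over $\Gamma$, and let $\delta(p)>\pi/4$. If a Euclidean Killing field is tangent to $\cC$ near $(0,p)$, then it is tangent to $F$ everywhere. In particular, if $\cC_0$ is a cone with closed link, then every complete connected shrinker asymptotic to $\cC_0\times\R^k$ away from the axis splits off $\R^k$.
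\end{cor}

The splitting is obtained in \cite{Liu} under the assumption that some complete shrinker is asymptotic to $\cC_0$.

\begin{cor}\label{minimal}
If $\cC$ is minimal and $\delta(p)>\pi/4$ for some $p$, then every complete connected self-shrinker asymptotic to $\cC$ over $\Gamma$ is a linear subspace.
\end{cor}

Two questions remain open here. The shrinker in Theorem \ref{sharp} is incomplete, and we do not know whether completeness lowers the threshold. We also do not treat convergence with multiplicity that holds only in the sense of varifolds.

\section{Preliminaries and Basic Estimates}

Give $\R\times\Gamma$ the product metric $h_0$. Let $N\Gamma$ be the normal bundle of $\gamma$ in the sphere, with its normal connection. Its pullback to $\R\times\Gamma$ is the normal bundle of $\cC$. We write $\nabla=(\partial_s,\nabla^\Gamma)$ for the covariant derivative, and $\Delta_\Gamma$ for the connection Laplacian along $\Gamma$. Complex sections are measured with the Hermitian metric.

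\begin{defn}\label{sheet}
A \emph{sheet} over $\Gamma$ is a smooth section $w$ of $N\Gamma$ on an open set $\mathcal U\subset\R\times\Gamma$ with the following properties.
\begin{enumerate}
\item For each compact $K\subset\Gamma$, the set $\mathcal U$ contains some $[s_K,\infty)\times K$, and $|w|+|\nabla w|\to0$ uniformly on $K$ as $s\to\infty$.
\item The map $X=e^s(\gamma+w)$ is a self-shrinking immersion.
\end{enumerate}
A shrinker $F:M\to\R^{n+m}$ is \emph{asymptotic to $\cC$ over $\Gamma$} if $X=F\circ\Phi$ for some sheet and some local diffeomorphism $\Phi:\mathcal U\to M$.
\end{defn}

\begin{rem}
Besides the usual $L^q$ and Schauder estimates \cite{LSU,Mor}, we use two classical facts. First, a $W^{2,q}$ solution, $q>m$, of a second order quasilinear strongly elliptic system in $m$ variables with real-analytic coefficients is real-analytic \cite[Chapter 6]{Mor}. In particular, self-shrinkers are real-analytic submanifolds. Second, on a real-analytic manifold, smooth functions can be approximated in $C^1$ by real-analytic ones \cite[\S2.5]{Hir}.
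\end{rem}

We first write down the equations. Let $W$ be a section with $(W,\nabla W)$ small, and put $X=e^s(\gamma+W)$. The induced metric is $e^{2s}h$, where $h=h(\theta,W,\nabla W)$ and $h(\theta,0,0)=h_0$. The tangent space of $X$ is a complement to $N\Gamma$. Let $\Pi$ be the projection onto $N\Gamma$ along it.

The $h_0$-Hessian of $X$ is $e^s(\nabla^2W+\ell)$, where $\ell$ is affine in $(W,\nabla W)$ with coefficients depending only on $\theta$. The trace of this Hessian in the induced metric differs from $H$ by a tangent vector. Therefore $\Pi H=e^{-s}\cQ(W)$, where
\[ \cQ(W)=h^{ab}(\theta,W,\nabla W)\nabla^2_{ab}W+b(\theta,W,\nabla W),\qquad b=\Pi(h^{ab}\ell_{ab}). \]
The coefficients do not depend on $s$. They are rational in $(W,\nabla W)$ and regular at zero. A family of such graphs moves by mean curvature exactly when
\begin{equation}\label{flow}
e^{2s}\partial_tW=\cQ(W).
\end{equation}
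Since $X-\partial_sX=-e^s\partial_sW$, we have $\Pi X=-e^s\partial_sW$. So the self-shrinker equation for a section $w$ is
\begin{equation}\label{shrink}
\cQ(w)=\tfrac12e^{2s}\partial_sw.
\end{equation}
The flow associated with a sheet $w$ is
\begin{equation}\label{assoc}
W(s,\theta,t)=w\big(s-\tfrac12\log(-t),\theta\big).
\end{equation}

In the next lemma we use analytic coordinates $x$ centered at a point of $\R\times\Gamma$, and an analytic frame of $N\Gamma$. We write $\mathbb B_\rho$ for the complex ball $\{|x|<\rho\}$.

\begin{lem}\label{gauss}
Suppose that $\gamma$ is real-analytic. Let $W_1,W_2$ be solutions of \eqref{flow} that are smooth near $x=0$ for $-T_0\le t\le0$ and vanish at $t=0$. Then there are $\kappa,T,c,C>0$ such that, for $-T\le t\le0$:
\begin{enumerate}
\item each $W_i(\cdot,t)$ extends holomorphically to $\mathbb B_\kappa$ and solves \eqref{flow} there, and each space-time derivative of $W_i$ is bounded on $\mathbb B_\kappa\times[-T,0]$;
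\item $|W_1-W_2|\le Ce^{-c/|t|}$ on $\mathbb B_{\kappa/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{analytic}, $W_i$ extends to a complex ball as a bounded holomorphic map with values in $C^1$ functions of $t$. It vanishes at $t=0$, so $(W_i,DW_i)=O(|t|)$ on a smaller ball. For small $|t|$ the coefficients of \eqref{flow} are therefore defined there, and the equation holds by the identity theorem. The equation and the Cauchy estimates then bound each derivative on a still smaller ball. This proves (1).

By (1), the difference $Z=W_1-W_2$ satisfies $|\partial_tZ|\le C(|Z|+|DZ|+|D^2Z|)$ on $\mathbb B_\kappa$. Put $M(\rho,t)=\sup_{\mathbb B_\rho}|Z(\cdot,t)|$. For $\rho+\epsilon\le\kappa$, the Cauchy estimates give
\[ M(\rho,t)\le C\epsilon^{-2}\int_t^0M(\rho+\epsilon,t')\,dt'. \]
Iterate this $k$ times with $\epsilon=\kappa/2k$ to obtain
\[ M(\kappa/2,t)\le C\frac{(C_1k^2|t|)^k}{k!}\le C(eC_1k|t|)^k, \]
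where $C,C_1$ do not depend on $k$. The choice $k=\lfloor(e^2C_1|t|)^{-1}\rfloor$ gives (2).
\end{proof}

\begin{prop}\label{strip}
Let $w$ be a sheet over $\Gamma$. Then its flow \eqref{assoc} extends smoothly by zero to $t=0$, and $\Gamma$ has a real-analytic structure in which $\gamma$ is analytic.

Moreover, let $K\subset\Gamma$ be compact and $J\ge1$. There are $\kappa,s_1,C>0$ and a section $\tilde w=\sum_{j=1}^Je^{-2js}w_j(\theta)$, with $w_j$ analytic, such that the following hold for $\theta$ near $K$ and $\re s>s_1$.
\begin{enumerate}
\item On $|\im s|<\kappa$, the section $w$ has a real-analytic extension that is holomorphic in $s$, and $\sum_{k\le2}|\nabla^k(w-\tilde w)|\le Ce^{-2(J+1)\re s}$.
\item For all values of $\im s$, we have $|\cQ(\tilde w)-\frac12e^{2s}\partial_s\tilde w|\le Ce^{-2J\re s}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Definition \ref{sheet}, $(W,\nabla W)$ extends continuously by zero to $t=0$. In a local frame, each component of $W$ thus solves a linear parabolic equation with continuous leading coefficients and bounded right side. Interior $L^q$ and Schauder estimates bound all derivatives of $W$ uniformly as $t\uparrow0$. Hence $W$ is smooth up to $t=0$.

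Near any point of the cone, the flow is therefore a Euclidean graph solving $\partial_tu=g^{ij}(Du)\partial_{ij}u$ smoothly up to $t=0$. By Lemma \ref{analytic}, the cone is locally a real-analytic submanifold. It is transverse to the unit sphere, so the same is true of the link. This gives the analytic structure.

Now apply Lemma \ref{gauss}(1) at the points $(0,\theta)$, $\theta\in K$. For large real $\sigma$, the function $s\mapsto W(s-\sigma,\theta,-e^{-2\sigma})$ extends $w$ holomorphically to a disc of fixed radius about $\sigma$. These extensions agree on overlaps.

The identity $W(s+a,\theta,e^{2a}t)=W(s,\theta,t)$ gives $\partial_t^jW(s,\theta,0)=e^{-2js}\partial_t^jW(0,\theta,0)$. This holds for real $s$, hence also for small complex $s$. Taylor's theorem in $t$ now yields (1), with $w_j=(-1)^j\partial_t^jW(0,\cdot,0)/j!$.

The expression in (2) is a holomorphic function of $e^{-2s}$ near zero. By (1) and \eqref{shrink}, it is $O(e^{-2Js})$ for real $s$. It therefore vanishes to order $J$ at zero, and (2) follows from the Schwarz lemma.
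\end{proof}

\section{Self-Shrinking Ends at Complex Radius}\label{complex}

Proposition \ref{strip} extends a sheet to a thin strip. In this section we widen the strip to the depth of the link.

\begin{thm}\label{extension}
Let $w$ be a sheet over $\Gamma$, let $p\in\Gamma$, and let $0<\alpha_0<\min\{\delta(p),\pi/2\}$. There is an $s_2$ such that, for every $\theta$ near $p$, the function $s\mapsto w(s,\theta)$ has a bounded holomorphic extension to
\[ \{\re s>s_2,\ |\im s|<\alpha_0\}. \]
\end{thm}

For complex $s$ the coefficients $h^{ab}$ are complex, so the equation is not exactly hyperbolic in $\im s$. The energy estimate then loses a derivative. We recover it from the ellipticity of the equation along spacelike contours.

\subsection{The contours}
Choose $\alpha_0<\alpha_1<d<\min\{\delta(p),\pi/2\}$, and choose $\beta\in(\alpha_1/d,1)$. Let $\Omega$ be a relatively compact open neighborhood of $\bar B_d(p)$. Apply Proposition \ref{strip} on $\bar\Omega$ with $J=m+4$, and put $z=w-\tilde w$.

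Let $\epsilon>0$ be a small number, depending only on $\beta$, to be fixed below. Take $l>\alpha_1/\epsilon$, and set
\[ K=[-l,l]\times\bar B_d(p)\ \subset\ U=(-2l,2l)\times\Omega. \]
Start from the function $\alpha_1(1-\dist(\theta,p)/d-|\sigma|/l)_+$. Smooth it, add a small positive constant, and approximate the result in $C^1$. This gives a real-analytic function $f(\sigma,\theta)$ near $\bar U$ such that, on $\bar U$,
\begin{gather*}
0<f<\pi/2,\qquad f(0,p)>\alpha_0,\qquad |\nabla^\Gamma f|\le\beta,\qquad|\partial_\sigma f|\le\epsilon,\\
f<\kappa/2\quad\text{outside }K.
\end{gather*}
Fix $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on an open neighborhood $U'$ of $K$.

Let $\sigma_0$ be large and put $\Lambda=e^{2\sigma_0}$. For $\tau\in[0,1]$, define
\[ \cD_\tau=\{(\sigma_0+\sigma+i\alpha,\theta):(\sigma,\theta)\in\bar U,\ 0\le\alpha\le\tau f(\sigma,\theta)\}. \]
Let $S_\tau$ be the top $\{\alpha=\tau f\}$ of this region. We call $\tau$ \emph{admissible} if $z$ has a real-analytic extension to a neighborhood of $\cD_\tau$ which is holomorphic in $s$ and satisfies
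\[ |z|+|\nabla z|\le\Lambda^{-1}\quad\text{on }\cD_\tau. \]
In the rest of this section, constants $C$ do not depend on $\Lambda$ or $\tau$.

By Proposition \ref{strip}(1), the value $\tau=0$ is admissible for large $\Lambda$, and
\begin{equation}\label{edge}
|z|+|\nabla z|+|\nabla^2z|\le C\Lambda^{-J-1}\qquad\text{where }\alpha=0\text{ or }(\sigma,\theta)\notin K.
\end{equation}

Suppose that $\tau$ is admissible. By analytic continuation, $w=\tilde w+z$ solves \eqref{shrink} on $\cD_\tau$. There $\tilde w$ is $O(\Lambda^{-1})$ in $C^2$, and $h^{ab}(\theta,w,\nabla w)=h_0^{ab}+O(\Lambda^{-1})$. Subtracting the expression in Proposition \ref{strip}(2) from \eqref{shrink}, we find
\begin{equation}\label{zeq}
\begin{gathered}
\partial_s^2z+\Delta_\Gamma z-\tfrac12e^{2s}\partial_sz=g,\\
|g|\le C\big(\Lambda^{-1}|\nabla^2z|+|\nabla z|+|z|+\Lambda^{-J}\big).
\end{gathered}
\end{equation}

Let $z_\tau(\sigma,\theta)$ be the restriction of $z$ to $S_\tau$, and put $y_\tau=\chi z_\tau$. By the chain rule, on $S_\tau$ we have $\partial_sz=Y_0z_\tau$ and $\nabla^\Gamma_jz=Y_jz_\tau$, where
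\[ Y_0=(1+i\tau\partial_\sigma f)^{-1}\partial_\sigma,\qquad Y_j=\nabla_j^\Gamma-i\tau(\nabla_j^\Gamma f)Y_0. \]
Thus $|\nabla z|$ is comparable to $|\nabla z_\tau|$, and $|\nabla^2z|\le C(|\nabla^2z_\tau|+|\nabla z_\tau|)$.

The operator $\partial_s^2+\Delta_\Gamma$ becomes an operator $A_\tau$ on $U$. Its coefficients do not depend on $\Lambda$, and its principal symbol is the scalar
\[ \lambda^2+\sum_j(\xi_j-i\tau\lambda\nabla_j^\Gamma f)^2,\qquad\lambda=\frac{\xi_0}{1+i\tau\partial_\sigma f}. \]
If $\partial_\sigma f=0$, the real part of this symbol is at least $(1-\beta^2)|\xi|^2$. We fix $\epsilon$ so small that the real part is always at least $\frac12(1-\beta^2)|\xi|^2$. Then the operators $A_\tau$ are uniformly strongly elliptic.

\subsection{A priori estimates}

\begin{lem}\label{elliptic}
If $\Lambda$ is large, $\tau$ is admissible and $q\in\{2,2m\}$, then
\[ \|y_\tau\|_{W^{2,q}}\le C\big(\Lambda\|y_\tau\|_{W^{1,q}}+\Lambda^{-J}\big). \]
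\end{lem}

\begin{proof}
We have
\[ |A_\tau y_\tau|\le C\big(\Lambda^{-1}|\nabla^2y_\tau|+\Lambda|\nabla y_\tau|+|y_\tau|+\Lambda^{-J}\big). \]
On $U'$ this follows from \eqref{zeq}, and outside $K$ it follows from \eqref{edge}. Apply the $L^q$ estimate for $A_\tau$ to the compactly supported section $y_\tau$. For large $\Lambda$, the first term on the right is absorbed.
\end{proof}

\begin{lem}\label{energy}
If $\Lambda$ is large and $\tau$ is admissible, then $\|y_\tau\|_{W^{1,2}}\le C\Lambda^{-J}$.
\end{lem}

\begin{proof}
Since $z$ is holomorphic in $s$, we have $\partial_\alpha z=i\partial_sz$. So \eqref{zeq} is the wave equation
\[ \partial_\alpha^2z-\Delta_\Gamma z=\tfrac i2e^{2s}\partial_\alpha z-g. \]
Define an energy density and a vector field along $\Gamma$ by
\[ \se=\tfrac12\big(|\partial_\alpha z|^2+|\nabla^\Gamma z|^2+|z|^2\big),\qquad\sj=\re\langle\nabla^\Gamma z,\partial_\alpha z\rangle. \]
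Then $|\sj|\le\se$, and
\begin{equation}\label{damping}
\begin{aligned}
\partial_\alpha\se-\divg_\Gamma\sj&=-\tfrac12|e^{2s}|\sin(2\alpha)\,|\partial_\alpha z|^2+\re\langle z-g,\partial_\alpha z\rangle\\
&\le C(\se+|g|^2).
\end{aligned}
\end{equation}
Here we used $0\le\alpha\le\pi/2$ to discard the only term of size $\Lambda$.

The admissible values form an interval, on which we set
\[ \cE(\tau)=\int_U\chi^2\big(\se+\tau\langle\nabla^\Gamma f,\sj\rangle\big)\Big|_{\alpha=\tau f}. \]
Since $|\nabla^\Gamma f|\le\beta<1$, the integrand is at least $(1-\beta)\chi^2\se$. Together with \eqref{edge}, this gives
\begin{equation}\label{coercive}
\|y_\tau\|_{W^{1,2}}^2\le C\big(\cE(\tau)+\Lambda^{-2J}\big).
\end{equation}
By the chain rule,
\[ \frac{d}{d\tau}\Big[\big(\se+\tau\langle\nabla^\Gamma f,\sj\rangle\big)\big|_{\alpha=\tau f}\Big]
=f\,(\partial_\alpha\se-\divg_\Gamma\sj)\big|_{\alpha=\tau f}+\divg_\Gamma\big(f\,\sj|_{\alpha=\tau f}\big). \]
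Multiply by $\chi^2$ and integrate the last term by parts. The resulting integrand is supported outside $K$, where \eqref{edge} applies. Hence \eqref{damping} gives
\[ \cE'(\tau)\le C\cE(\tau)+C\int_U\chi^2|g|^2\big|_{\alpha=\tau f}+C\Lambda^{-2J}. \]
By \eqref{zeq}, \eqref{edge} and Lemma \ref{elliptic} with $q=2$,
\begin{align*}
\int_U\chi^2|g|^2\big|_{\alpha=\tau f}&\le C\big(\Lambda^{-2}\|y_\tau\|^2_{W^{2,2}}+\|y_\tau\|^2_{W^{1,2}}+\Lambda^{-2J}\big)\\
&\le C\big(\|y_\tau\|^2_{W^{1,2}}+\Lambda^{-2J}\big).
\end{align*}
Using \eqref{coercive}, we conclude that $\cE'\le C(\cE+\Lambda^{-2J})$. Also $\cE(0)\le C\Lambda^{-2J}$, by \eqref{edge}. Gr\"onwall's inequality and \eqref{coercive} finish the proof.
\end{proof}

\begin{cor}\label{improve}
If $\Lambda$ is large and $\tau$ is admissible, then $\|y_\tau\|_{W^{2,2m}}\le C\Lambda^{-2}$, and $|z|+|\nabla z|\le C\Lambda^{-2}$ on $\cD_\tau$.
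\end{cor}

\begin{proof}
The Gagliardo--Nirenberg inequality gives
\[ \|y_\tau\|_{W^{1,2m}}\le C\|y_\tau\|_{W^{2,2m}}^{\frac{m+1}{m+3}}\|y_\tau\|_{L^2}^{\frac2{m+3}}. \]
Insert this into Lemma \ref{elliptic}, and use Young's inequality and Lemma \ref{energy}. Since $J=m+4$, we get
\[ \|y_\tau\|_{W^{2,2m}}\le C\Lambda^{\frac{m+3}2}\|y_\tau\|_{L^2}+C\Lambda^{-J}\le C\Lambda^{-2}. \]
The embedding $W^{2,2m}\subset C^{1,1/2}$ and \eqref{edge} give the pointwise bound on $S_\tau$. Finally, $\cD_\tau$ is the union of the contours $S_{\tau'}$ with $\tau'\le\tau$.
\end{proof}

\subsection{Continuation}

\begin{proof}[Proof of Theorem \ref{extension}]
Take $\Lambda$ so large that the pointwise bound in Corollary \ref{improve} is at most $\frac12\Lambda^{-1}$. Since $\cD_\tau$ is compact, the admissible values then form a relatively open interval in $[0,1]$ containing $0$. We show that its supremum $\tau_*$ is admissible.

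The derivative $\partial_\tau z_\tau=if\partial_sz$ is bounded. So $z_\tau$ converges uniformly to a limit $z_*$ as $\tau\uparrow\tau_*$. By Corollary \ref{improve}, on $U'$ the convergence also holds in $C^1$ and weakly in $W^{2,2m}$.

It follows that $z_*$ solves, on $U'$, the system obtained from \eqref{shrink} for $\tilde w+z$ by substituting
\[ s=\sigma_0+\sigma+i\tau_*f,\qquad\partial_s=Y_0,\qquad\nabla_j^\Gamma=Y_j. \]
This system is quasilinear and has real-analytic coefficients. Its principal symbol is within $O(\Lambda^{-1})$ of that of $A_{\tau_*}$, so it is strongly elliptic. Hence $z_*$ is real-analytic on $U'$.

Now let $\sigma$ be complex. Since $\partial s/\partial\sigma=1+i\tau_*\partial_\sigma f\ne0$, we obtain a real-analytic extension of $z_*$, holomorphic in $s$, to a neighborhood of the part of $S_{\tau_*}$ over $U'$. For fixed $\theta$, the difference between this extension and $z$ is holomorphic on one side of an analytic arc and tends to zero on the arc. By Schwarz reflection it vanishes. Thus $z$ extends across $S_{\tau_*}$ over $U'$. Outside $K$ it does so by Proposition \ref{strip}. The bound $|z|+|\nabla z|\le\Lambda^{-1}$ holds on $\cD_{\tau_*}$ by continuity. So $\tau_*$ is admissible, and therefore $\tau_*=1$.

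Since $f(0,p)>\alpha_0$, there is an $\epsilon'>0$, independent of $\sigma_0$, such that $\cD_1$ contains
\[ \{|\re s-\sigma_0|<\epsilon',\ 0\le\im s\le\alpha_0\}\times B_{\epsilon'}(p). \]
On this set $|w|\le C\Lambda^{-1}$. The extensions for different large $\sigma_0$ agree on overlaps, because they agree for real $s$. Reflection in the real axis gives the lower half of the strip.
\end{proof}

\section{Unique Continuation on Wide Sectors}\label{unique}

We begin with the form of Watson's theorem that we need.

\begin{lem}\label{watson}
Let $\alpha_0>\pi/4$, and let $\psi$ be bounded and holomorphic on $\{\re s>s_2,\ |\im s|<\alpha_0\}$. If $|\psi(s)|\le C\exp(-ce^{2s})$ for large real $s$, with $c>0$, then $\psi\equiv0$.
\end{lem}

\begin{proof}
Put $\zeta=e^{\nu s}$, where $\nu=\pi/(2\alpha_0)<2$. As a function of $\zeta$, $\psi$ is bounded and holomorphic on a half-plane $\re\zeta\ge R$. On the real axis it decays faster than every exponential.

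For $k>0$, the function $e^{k(\zeta-R)}\psi$ has exponential type, and it is bounded on the boundaries of the two quadrants of this half-plane. By the Phragm\'en--Lindel\"of principle it is bounded in each quadrant. A second application, in the half-plane, bounds it by $\sup|\psi|$. Now let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $w_1,w_2$ be sheets, with flows $W_1,W_2$, and choose $\pi/4<\alpha_0<\min\{\delta(p),\pi/2\}$. For $\theta$ near $p$ and large real $s$, Proposition \ref{strip} and Lemma \ref{gauss}(2) give
\[ |w_1-w_2|(s,\theta)=|W_1-W_2|(0,\theta,-e^{-2s})\le C\exp(-ce^{2s}). \]
By Theorem \ref{extension} and Lemma \ref{watson}, $w_1=w_2$ for $\theta$ near $p$ and $s>s_2$. Every compact subset of $\Gamma$ lies in a connected, relatively compact open set containing $p$. Over this set both sheets are real-analytic for large $s$, so they agree there.

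For the second statement, let $A$ be the set of $x\in M_1$ having a neighborhood whose image is also the image of an open subset of $M_2$. This set is open, and we have just shown that it is nonempty.

Suppose that $x_k\in A$ and $x_k\to x$, and let $x_k'\in M_2$ be corresponding points. By properness, a subsequence of $x_k'$ converges to some $x'$. The images and tangent planes at $x$ and $x'$ agree. Near these points, both immersions are analytic graphs over one disc in the common tangent plane. The two graphs agree on an open set, hence everywhere, and so $x\in A$. Thus $A=M_1$ and $F_1(M_1)\subset F_2(M_2)$. The reverse inclusion is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mult}]
The number $\delta(p)$ is the largest radius of an open ball in $T_p\Gamma$ on which $\exp_p$ is defined. It is therefore unchanged on passing to the universal cover $\tilde\Gamma$. Pull the sheet back to $\tilde\Gamma$, and compare it with its image under a deck transformation of $\tilde\Gamma\to\Gamma$. By Theorem \ref{main} they agree near infinity on compact sets. So the finitely many local branches of the sheet over any small open subset of $\Gamma$ agree for large $s$.
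\end{proof}

\begin{proof}[Proof of Corollary \ref{symm}]
Write the Killing field as $Ax+b$, and let $\phi_a$ be its flow. Near $\gamma(p)$, the shrinking flow is the normal graph of $v(x,t)=e^sW(s,\theta,t)$, where $x=e^s\gamma(\theta)$. For small $a$, the isometry $\phi_a$ preserves the cone locally. Hence $v^a(x,t)=d\phi_a\,v(\phi_a^{-1}x,t)$ is another normal graph that moves by mean curvature and vanishes at $t=0$.

Fix $x$ near $\gamma(p)$. By Lemma \ref{gauss}(2), $|v-v^a|\le Ce^{-c/|t|}$. By Theorem \ref{extension}, both $v$ and $v^a$ are bounded holomorphic functions of $-\frac12\log(-t)$ on a half-strip of half-width greater than $\pi/4$. This half-strip is independent of $x$ and $a$. Lemma \ref{watson} gives $v=v^a$.

So for each small $|t|$, we have $(\sqrt{-t}\,AF+b)^\perp=0$ on an open subset of $M$, and by analyticity on all of $M$. Using two values of $t$, we get $(AF)^\perp=b^\perp=0$.

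The link of $\cC_0\times\R^k$, away from the axis, has depth $\pi/2$ along the link of $\cC_0$. So every constant vector in $\R^k$ is tangent to $F$. If $F$ is complete, its image is invariant under these translations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minimal}]
Here $w=0$ is a sheet. By Theorem \ref{main}, $F^\perp=0$ on an open set, and hence everywhere. An integral curve of the tangent field $-F$ has finite length, so by completeness it converges to a point $q$ with $F(q)=0$. Near $q$, the image is a smooth submanifold ruled by segments through the origin, and so it lies in its tangent plane at $q$. Analyticity and completeness show that the image is this plane.
\end{proof}

\section{Non-Uniqueness on the Critical Sector}\label{example}

We first construct a surface in $\R^3$. Write points of the plane as $x=x_1+ix_2=re^{i\varphi}$. The graph of $u$ is a self-shrinker exactly when
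\begin{equation}\label{graph}
Lu:=\Delta u-\tfrac12x\cdot Du+\tfrac12u=\frac{u_iu_ju_{ij}}{1+|Du|^2}.
\end{equation}
We seek a solution that decays faster than any Gaussian in each closed subsector of $\{|\varphi|<\pi/4\}$. To this end we use the conformal coordinate
\[ \eta=\eta_1+i\eta_2=x^2\log x,\qquad\eta_1=r^2(\cos2\varphi\,\log r-\varphi\sin2\varphi), \]
on the region $\{r>e,\ |\varphi|<\pi/4\}$.

In terms of $\xi=\log x$, the function $\log\eta=2\xi+\log\xi$ has derivative with positive real part on a convex set, and $|\im\log\eta|<\pi$. So $\eta$ is injective. Also $\eta_1<0$ on the two sides $\varphi=\pm\pi/4$, and $\eta\to\infty$ as $r\to\infty$. Therefore the image contains the half-plane $\Hp=\{\eta_1>R\}$ when $R$ is large. We regard $x$ and $r$ as functions on $\Hp$.

Substituting $u=e^{r^2/8}v$, we compute
\[ Lu=e^{r^2/8}|\eta'|^2Pv,\qquad P=\Delta_\eta-V,\qquad V=\frac{\frac1{16}-r^{-2}}{|2\log x+1|^2}. \]
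Since $|\eta|$ is comparable to $r^2\log r$, the potential $V$ is bounded and
\begin{equation}\label{potential}
|\nabla_\eta V|\le\frac{C}{r^2\log^4r}\le\frac{C}{\eta_1\log^3\eta_1}.
\end{equation}
Define the weight
\[ \phi(\eta_1)=-\eta_1-\int_R^{\eta_1}\frac{dt}{\log t}. \]
For large $R$ we have $\eta_1\le-\phi\le\frac32\eta_1$ on $\Hp$. Moreover $\phi''=1/(\eta_1\log^2\eta_1)$.

\begin{lem}\label{inverse}
If $R$ is large, there is a linear operator $T$ with $PTg=g$ on $\Hp$ and
\[ \int_\Hp e^{-2\phi}(Tg)^2\le\int_\Hp\frac{e^{-2\phi}g^2}{\phi''}, \]
defined for all $g$ for which the right side is finite.
\end{lem}

\begin{proof}
We use the standard duality between Carleman estimates and solvability. Let $\psi\in C_c^\infty(\Hp)$ and $\Psi=e^\phi\psi$. Then $e^\phi P\psi=\mathsf S\Psi+\mathsf A\Psi$, where
\[ \mathsf S=\Delta_\eta+(\phi')^2-V,\qquad\mathsf A=-2\phi'\partial_1-\phi''. \]
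Integration by parts gives
\[ 2\int\mathsf S\Psi\,\mathsf A\Psi=\int4\phi''(\partial_1\Psi)^2+\big(4(\phi')^2\phi''-\phi''''-2\phi'\partial_1V\big)\Psi^2. \]
We have $1\le|\phi'|\le2$. By \eqref{potential}, both $\phi''''$ and $\partial_1V$ are $o(\phi'')$ as $\eta_1\to\infty$. So for large $R$,
\[ \int\phi''e^{2\phi}\psi^2\le\int e^{2\phi}(P\psi)^2. \]
It follows that $e^\phi P\psi\mapsto\int g\psi$ is a bounded functional on a subspace of $L^2(\Hp)$. Its squared norm is at most $\int e^{-2\phi}g^2/\phi''$. Let $e^{-\phi}Tg$ be its Riesz representative in the closure of that subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Fix $R$ as in Lemma \ref{inverse}. All balls and H\"older norms below refer to the coordinate $\eta$. Let
\[ G=\{\eta\in\Hp:\eta_1\ge r^2,\ \eta_1\ge R+4\}. \]
For functions $v$ on $\{\eta_1>R+2\}$, and for functions $g$ supported in $G$, set
\[ \|v\|=\sup_{\eta_1\ge R+3}e^{\eta_1}\|v\|_{C^{2,1/2}(B_1(\eta))},\qquad\|g\|_*=\sup_{\eta_1\ge R+3}e^{2\eta_1}\|g\|_{C^{1/2}(B_1(\eta))}. \]
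On $G$ we have $|\eta|\le C\eta_1\log\eta_1$. Hence
\[ \int\frac{e^{-2\phi}g^2}{\phi''}\le C\|g\|_*^2\int_Ge^{-\eta_1}\eta_1\log^2\eta_1\le C\|g\|_*^2. \]
Lemma \ref{inverse} and the interior Schauder estimates on the balls $B_2(\eta)$ now give
\begin{equation}\label{Tbound}
\|Tg\|\le C\|g\|_*.
\end{equation}

Next we produce a solution of the linear equation. Let $g_0\ge0$ be smooth, not identically zero, and supported in a closed disc $D\subset\{R<\eta_1<R+1\}$. Put $v_0=Tg_0$. The same estimates show that $\|v_0\|<\infty$, and $Pv_0=0$ outside $D$.

We claim that $v_0$ does not vanish on any open subset of $\Hp\setminus D$. Otherwise, by analyticity, $u_0=e^{r^2/8}v_0$ would have compact support. The operator $L$ is symmetric with respect to $e^{-r^2/4}dx$, and $Lx_1=0$. We would then get $\int x_1(Lu_0)e^{-r^2/4}dx=0$. This is impossible, since $x_1>0$ on the sector, while $Lu_0\ge0$ and $Lu_0\not\equiv0$.

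We now correct $v_0$ to a solution of \eqref{graph}. That equation reads $Pv=\mathcal N(v)$, where
\[ \mathcal N(v)=\frac{e^{-r^2/8}}{|\eta'|^2}\,\frac{u_iu_ju_{ij}}{1+|Du|^2},\qquad u=e^{r^2/8}v, \]
and the derivatives of $u$ are taken in $x$. On unit balls meeting $G$ we have $r^2\le\eta_1+C$. The change of variables contributes only powers of $r$. So on these balls
\begin{equation}\label{udecay}
\|u\|_{C^{1/2}}+\|Du\|_{C^{1/2}}+\|D^2u\|_{C^{1/2}}\le Ce^{-3\eta_1/4}\|v\|.
\end{equation}
Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[ \chi=\chi_0(\eta_1-r^2)\,\chi_0(\eta_1-R-4). \]
This function is supported in $G$ and has bounded gradient in $\eta$. Since $\mathcal N$ is cubic and $\frac94>2$, estimate \eqref{udecay} gives, for $\|v\|,\|v'\|\le1$,
\[ \|\chi\mathcal N(v)-\chi\mathcal N(v')\|_*\le C(\|v\|+\|v'\|)^2\|v-v'\|. \]
By \eqref{Tbound}, for small $\epsilon>0$ the map $v\mapsto\epsilon v_0+T(\chi\mathcal N(v))$ is a contraction of the ball $\{\|v\|\le2\epsilon\|v_0\|\}$. Its fixed point satisfies $\|v-\epsilon v_0\|\le C\epsilon^3$.

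The function $u=e^{r^2/8}v$ solves \eqref{graph} on the open set $\{\eta_1>r^2+1,\ \eta_1>R+5\}$. Let $\mathcal V$ be the component of this set that contains all large positive real $x$. In each closed subsector of $\{|\varphi|<\pi/4\}$ we have $\eta_1\ge cr^2\log r$ for large $r$. So $\mathcal V$ contains each such subsector outside a bounded set.

By \eqref{udecay} and interior estimates at scale $1/r$, every derivative of $u$ is $O(e^{-cr^2\log r})$ in each of these subsectors. For small $\epsilon$, the function $v$ is nonzero at a chosen point of $\mathcal V$ where $v_0\ne0$. As $u$ is analytic, it vanishes on no open subset of $\mathcal V$.

Finally, the product of the graph of $u$ with $\R^{m-2}$ is a self-shrinker in $\R^{m+1}\subset\R^{n+m}$. It is the graph of the section
\[ w(s,\theta)=e^{-s}u(e^s\theta_1,e^s\theta_2)\,\mathbf e_{m+1}. \]
On compact subsets of $\Gamma=\{\theta_1>|\theta_2|\}$, this section is defined for large $s$ and tends to zero with all derivatives. It is the required sheet. The depth of $\theta\in\Gamma$ is $\arcsin((\theta_1-|\theta_2|)/\sqrt2)$, whose maximum is $\pi/4$.
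\end{proof}

\appendix
\section{Analyticity for Parabolic Systems}

Spatial analyticity for parabolic systems is classical \cite{Fr}. We need it uniformly up to the final time. We include a proof by Angenent's parameter trick \cite{An}, in the localized form of \cite{EPS}.

\begin{lem}\label{analytic}
Let $B\subset\R^m$ be a ball centered at $0$. Let $u:\bar B\times[-T,0]\to\R^n$ be a smooth solution of
\[ \partial_tu=a^{ij}(x,u,Du)\partial_{ij}u+b(x,u,Du). \]
Assume that the $a^{ij}$ are scalars forming a positive definite matrix, and that $a^{ij}$ and $b$ are real-analytic near the range of $(x,u,Du)$. Then $x\mapsto u(x,\cdot)$ extends to a complex ball about $0$ as a bounded holomorphic map into $C^1([-T/2,0];\C^n)$.
\end{lem}

\begin{proof}
Choose $\chi\in C_c^\infty(B)$ with $\chi(0)=1$. Choose a smooth function $\vartheta(t)$ that vanishes near $-T$ and equals $1$ on $[-T/2,0]$. For small $\mu\in\R^m$, put
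\[ u_\mu(x,t)=u(x+\vartheta(t)\chi(x)\mu,t). \]
By the chain rule, $u_\mu$ solves a quasilinear system $\mathcal F(\mu,u_\mu)=0$ which reduces to the original one at $\mu=0$. Its coefficients are smooth in $(x,t)$, and they extend holomorphically in $\mu$, the unknown, and its gradient. Also $u_\mu=u$ near the parabolic boundary.

Let $\mathcal X$ be the space of complex $\psi\in C^{2+1/2,\,1+1/4}(\bar B\times[-T,0])$ that vanish on the parabolic boundary and have $\partial_t\psi=0$ at $t=-T$. Let $\mathcal Y$ be the space of complex functions in $C^{1/2,\,1/4}$ that vanish at $t=-T$. Then $(\mu,\psi)\mapsto\mathcal F(\mu,u+\psi)$ is a holomorphic map from a neighborhood of zero in $\C^m\times\mathcal X$ to $\mathcal Y$.

Its derivative in $\psi$ at zero is a linear parabolic operator with scalar principal part. By Schauder theory \cite{LSU}, this operator is an isomorphism from $\mathcal X$ to $\mathcal Y$. The implicit function theorem gives a holomorphic family $\psi_\mu$ of solutions. By local uniqueness, $u+\psi_\mu=u_\mu$ for small real $\mu$. Evaluation at $x=0$ gives the required extension of $\mu\mapsto u(\mu,\cdot)$.
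\end{proof}

\end{document}
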